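\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Wolff's theorem for planar elliptic operators]{Wolff's theorem for planar elliptic operators and the square Dini condition}
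\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the elliptic measure of a real, not necessarily symmetric, divergence-form operator on an arbitrary bounded planar domain is carried by a set of $\sigma$-finite length, as soon as the modulus of continuity $\eta$ of the coefficients satisfies $\int_0^1\eta(r)^2\,dr/r<\infty$. The condition is optimal: for each concave modulus that violates it, we construct an operator and a Jordan domain whose elliptic measure vanishes on all sets of $\sigma$-finite length.

The proof rests on treating scalar and antisymmetric variations of the coefficients as drifts. It does not use Wolff's theorem for the Laplacian, and so gives a new proof of that theorem. We include applications to continuous coefficients and to operators with first-order terms.
\end{abstract}

\maketitle

\noindent{\bf Key words.} elliptic measure, $\sigma$-finite length, square Dini condition, drift perturbations.

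\tableofcontents

\section{Introduction}

This article concerns the size of the sets that carry elliptic measure in the plane. Wolff proved that planar harmonic measure always lives on a set of $\sigma$-finite length, however large the boundary may be. We determine exactly how much continuity the coefficients of an elliptic operator need for the same statement to hold. No flatness, connectivity or capacity density is assumed on the boundary.

We begin with the harmonic case and the earlier work on variable coefficients. Our theorems are stated in Section \ref{sec.results}.

\subsection{A brief review of the harmonic case}
Let $A$ be a real $2\times2$ matrix function on $\R^2$ with
\begin{equation}\label{eq.ell}
A(x)\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A(x)\xi|\le\Lambda|\xi|\qquad\text{for }x,\xi\in\R^2,
\end{equation}
and let $L=-\dv A\nabla$. Given a bounded domain $\Omega$ and $x_0\in\Omega$, the \emph{elliptic measure} $\omega=\omega_L^{x_0}$ is the probability measure on $\partial\Omega$ for which $\int f\,d\omega$ is the value at $x_0$ of the Perron solution of $Lv=0$ with continuous data $f$. By \emph{length} we mean the Hausdorff measure $\mathcal H^1$.

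Suppose that $A=I$. For simply connected domains, Makarov \cite{mak} proved that $\omega$ has dimension one, and Pommerenke \cite{pom} showed that it is carried by a set of $\sigma$-finite length. Jones and Wolff \cite{jw} proved that the dimension is at most one in every domain, using an integral identity for the logarithm of the gradient of the Green function that Carleson \cite{car} had applied to Cantor sets. Wolff \cite{wol} then obtained $\sigma$-finite length in every domain. The last two proofs involve delicate modifications of the domain. The analogous statements are false in $\R^3$ \cite{wol2}.

\subsection{History of the problem for variable coefficients}
\subsubsection{Counterexamples and positive results}
Ellipticity alone does not suffice. Sweezy \cite{swe} constructed planar elliptic measures of dimension arbitrarily close to $2$. Following David and Mayboroda \cite{dm}, Perstneva \cite{per} found scalar coefficients whose elliptic measure on a snowflake is comparable to its Hausdorff measure.

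The closest positive result is due to Guill\'en-Mola, Prats and Tolsa \cite{gpt}. They proved Wolff's conclusion for Lipschitz, possibly non-symmetric, matrices in Reifenberg flat domains with small constant. Guill\'en-Mola \cite{gm} later bounded the dimension of $\omega$ in situations where a quasiconformal map relates it to a harmonic measure; see \cite{gm2} for related work on packing dimension. To our knowledge the following has remained open.

\begin{question}\label{q1}
Does Wolff's theorem hold in every planar domain for all sufficiently regular matrices?
\end{question}

If $A$ is symmetric, Dini continuous and of determinant one, isothermal coordinates are bi-Lipschitz and reduce the problem to \cite{wol}. For a general matrix they leave behind a scalar factor and an antisymmetric part. Below the Dini class they need not be Lipschitz, so they need not preserve $\sigma$-finite length.

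\subsubsection{Quadratic conditions}
On smooth domains, the threshold for absolute continuity of $\omega$ is a square Dini condition \cite{cfk,fjk}, which Fefferman, Kenig and Pipher \cite{fkp} refined to a Carleson condition on the difference of two matrices. Feneuil and Poggi \cite{fp} added two kinds of perturbations that may change the matrix at the boundary. With $J$ the rotation by $\pi/2$, their starting point reads
\begin{equation}\label{eq.fp}
\dv(mA\nabla v)=m\dv(A\nabla v)+A\nabla v\cdot\nabla m,\qquad \dv(mJ\nabla v)=J\nabla v\cdot\nabla m .
\end{equation}
Thus a scalar factor or an antisymmetric term acts only through a drift. They showed that such a drift can be controlled by its \emph{square}, integrated against the Green function, with no reference to a surface measure. It is natural to look for a quadratic threshold in our problem as well.

\begin{question}\label{q2}
For which moduli of continuity of $A$ does Wolff's theorem hold?
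\end{question}

\subsection{Main results}\label{sec.results}
We say that $A$ is \emph{square Dini} if, for some nondecreasing $\eta$,
\begin{equation}\label{eq.dini}
|A(x)-A(y)|\le\eta(|x-y|)\quad\text{for }x,y\in\R^2,\qquad\text{and}\qquad\int_0^1\eta(r)^2\,\frac{dr}r<\infty .
\end{equation}
Our first theorem answers Question \ref{q1}.

\begin{theorem}[Square Dini implies $\sigma$-finite length]\label{Main1}
Let $A$ satisfy \eqref{eq.ell} and \eqref{eq.dini}, and let $\Omega\subset\R^2$ be any bounded domain. Then
\[
\limsup_{r\to0}\frac{\omega(B(x,r))}r>0\qquad\text{for $\omega$-a.e. }x\in\partial\Omega .
\]
In particular, $\omega(F)=1$ for some Borel set $F\subset\partial\Omega$ of $\sigma$-finite length.
\end{theorem}

We deduce it from a local statement, which applies equally to Green functions of unbounded domains. Write $\D_Av=\dv(A\nabla v)$. For a function $G\ge0$ on an open set $U$, put
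\[
m_G(x,r)=\esssup_{B(x,r)}G,\qquad \Z(G)=\{x\in U: m_G(x,r)\to0\text{ as }r\to0\}.
\]

\begin{theorem}[Local version for subsolutions]\label{Main2}
Let $A$ satisfy \eqref{eq.ell} and \eqref{eq.dini}. Let $G\in W^{1,2}_{\rm loc}(U)$ be nonnegative, and suppose that $\mu=\D_AG$ is a nonnegative measure. Then
\begin{equation}\label{eq.main2}
\mu\big(\{x\in U: m_G(x,r)=o(r)\text{ as }r\to0\}\big)=0 .
\end{equation}
Moreover, $\limsup_{r\to0}\mu(B(x,r))/r>0$ for $\mu$-a.e. $x\in\Z(G)$.
\end{theorem}

The next theorem completes the answer to Question \ref{q2}.

\begin{theorem}[Optimality of the square Dini condition]\label{Main3}
Let $\eta$ be continuous, concave and nondecreasing on $[0,\infty)$, with $\eta(0)=0$ and $\int_0^1\eta(r)^2\,dr/r=\infty$. There exist a bounded Jordan domain $\Omega$ and a symmetric matrix $A$ with
\[
\det A=1,\qquad|A-I|\le\tfrac12,\qquad|A(x)-A(y)|\le\eta(|x-y|),
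\]
such that $\omega(F)=0$ for every Borel set $F$ of $\sigma$-finite length.
\end{theorem}

For example, Wolff's theorem holds for the modulus $(\log\frac1r)^{-s}$ if and only if $s>1/2$.

Let us describe the proof of Theorem \ref{Main2}. Suppose that $G$ vanishes faster than linearly on a compact set $E$. We construct a Lipschitz substitute $u$ for $G$, which solves an equation with smoothed coefficients $a$ and with a drift that keeps it below a multiple of the distance to $E$. The function $\log|\nabla u|$ is a solution up to errors that are \emph{linear} in $\nabla a$. Estimating these errors in absolute value would require a Dini condition.

Here the idea of Feneuil and Poggi enters. In the plane, $a\nabla u$ and $J\nabla u$ form a basis. Hence the errors are combinations of the two drifts in \eqref{eq.fp}, with $m$ running over the entries of $a$. We show in Lemma \ref{lm.drifts} that both obey a quadratic estimate. It follows that $u$ vanishes only linearly at most places where it loses mass. An additive perturbation estimate, in the spirit of \cite{fkp}, carries this information back to $G$.

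The theorems of \cite{fp} need Harnack chains and doubling, so we use their mechanism rather than their statements. We also borrow the use of $\log|\nabla u|$ from \cite{car,jw,wol,gpt}, the classical first-order system for the gradient of a planar solution (see \cite[Chapter 16]{aim}), and Moser's logarithmic test functions. The example in Theorem \ref{Main3} is a smooth version of the familiar snowflake whose angles are not square summable, combined with a change of variables as in \cite{cfk,swe}.

Section \ref{S2} collects standard facts and Section \ref{S3} studies $u$. Theorems \ref{Main1} and \ref{Main2} are proved in Section \ref{S4}, and Theorem \ref{Main3} in Section \ref{S5}.

\subsection{Applications of the main results}
Reading \eqref{eq.fp} backwards, we can allow first-order terms.

\begin{corollary}[Operators with drift]\label{cor.drift}
Theorem \ref{Main1} holds for $-\dv A\nabla+\bb\cdot\nabla$ whenever $\bb\in L^\infty(\R^2,\R^2)$.
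\end{corollary}

\begin{proof}
On a disc $D\supset\overline\Omega$, consider the equation $\dv(A^T\nabla m+m\bb)=0$. If a solution $m\in W^{1,2}(D)$ has nonnegative boundary values, testing with $\min(m^-,s)$ and using the Poincar\'e inequality give $|\{m\le-s\}|\le C|\{-s<m<0\}|$. Letting $s\to0$ shows that $m\ge0$. In particular solutions are unique, so the Fredholm alternative provides one with boundary values $1$. It is positive and locally H\"older continuous.

Write $A^T\nabla m+m\bb=J\nabla\tau$. By Caccioppoli's inequality and Morrey's lemma, $\tau$ is locally H\"older continuous. By \eqref{eq.fp},
\[
m\,(-\D_Av+\bb\cdot\nabla v)=-\dv\big((mA+\tau J)\nabla v\big)
\]
in the weak sense. The two operators have the same solutions in $\Omega$, hence the same elliptic measure. The matrix $mA+\tau J$ is elliptic and square Dini on a smaller closed disc containing $\Omega$. Extend it by the nearest point projection and apply Theorem \ref{Main1}.
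\end{proof}

The failure in Theorem \ref{Main3} is not visible at the level of dimension. The proof of this last fact adapts the quasiconformal approach of \cite{gm}.

\begin{corollary}[Continuous coefficients]\label{cor.cont}
If $A$ is continuous and satisfies \eqref{eq.ell}, then in every bounded planar domain $\omega$ is carried by a set of Hausdorff dimension at most $1$.
\end{corollary}

\begin{proof}
Let $G$ be the Green function of (E3) below, and fix $K>1$ and $x_1\in\partial\Omega$. After subtracting a constant antisymmetric matrix and making a linear change of variables, we may assume that $A(x_1)=I$. Let $U$ be a small disc around $x_1$. At points of $U$ where $\nabla G\ne0$, write $A^T\nabla G=p\nabla G+qJ\nabla G$, and let $\sigma$ have the matrix
\[
\begin{pmatrix}p&q\\ q&(1+q^2)/p\end{pmatrix}
\]
in the basis $(\nabla G,J\nabla G)$. Put $\sigma=I$ elsewhere. Then $\sigma$ is symmetric, $\det\sigma=1$, and $\D_\sigma G=\omega$ in $U$. If $U$ is small, the eigenvalues of $\sigma$ lie in $[1/K,K]$.

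The measurable Riemann mapping theorem \cite{aim} gives a $K$-quasiconformal map $\phi$ of the plane with $D\phi^TD\phi=(\det D\phi)\sigma^{-1}$. Then $G\circ\phi^{-1}\in W^{1,2}_{\rm loc}(\phi(U))$ has Laplacian $\phi_*\omega$. By Theorem \ref{Main2} and (E4), this measure is carried by a set of $\sigma$-finite length. As $\phi^{-1}$ is locally $1/K$-H\"older, $\omega|_U$ is carried by a set of dimension at most $K$. Cover $\partial\Omega$ by finitely many such sets $U$, and intersect the resulting carriers of $\omega$ along a sequence $K\to1$.
\end{proof}

\section{Assumptions and elliptic theory}\label{S2}

We write $B_r=B(0,r)$. In Sections \ref{S2}--\ref{S4}, $A$ satisfies \eqref{eq.ell} and \eqref{eq.dini}, and we may assume that $\eta\le2\Lambda$. The constants $C$, and those implicit in $\lesssim$, depend only on $\Lambda$ and on a bound for the integral in \eqref{eq.dini}.

We use freely the linear theory in \cite[Chapters 6 and 8]{gt}: the maximum principle, the Harnack inequality, and the $C^\alpha$, $C^{1,\alpha}$ and Schauder estimates. We also need the following facts.

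\begin{itemize}
\item[(E1)] \emph{Caccioppoli and Moser estimates.} If $v\ge0$ and $\D_Av\ge0$ in $B(x,2r)$, then
\[
\esssup_{B(x,r)}v+\|\nabla v\|_{L^2(B(x,r))}+\int_{B(x,r)}\D_Av\lesssim r^{-2}\int_{B(x,2r)}v .
\]
\item[(E2)] \emph{Green function of a disc} \cite{tkb}. In a disc of radius $r$, the Green function is at most $C\log(4r/|y-z|)$.
\item[(E3)] \emph{Green function and elliptic measure} (see \cite{lsw,hkm,dk}). Let $\Omega$ be a bounded domain, and let $G$ be the Green function of $-\D_{A^T}$ with pole $x_0$, extended by zero. Then $G\ge0$, $G\in W^{1,2}_{\rm loc}(\R^2\setminus\{x_0\})$, and $\D_{A^T}G=\omega$ in $\R^2\setminus\{x_0\}$. Regular boundary points belong to $\Z(G)$. The irregular ones form a set of zero capacity, so $\omega(\Z(G))=1$.
\item[(E4)] \emph{Densities} \cite[Theorem 6.9]{mat}. For a Radon measure $\mu$, the set of points $x$ where $\limsup_{r\to0}\mu(B(x,r))/r>0$ has $\sigma$-finite length. If this set is $\mu$-null, then $\mu$ vanishes on every set of $\sigma$-finite length.
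\end{itemize}
Facts (E1)--(E3) require only \eqref{eq.ell}.

\begin{lemma}[Zero density implies fast vanishing]\label{lm.growth}
Let $G$ and $\mu$ be as in Theorem \ref{Main2}. If $x\in\Z(G)$ and $\mu(B(x,r))=o(r)$, then $m_G(x,r)=o(r)$.
\end{lemma}

\begin{proof}
Let $H$ solve $\D_AH=0$ in $B(x,2r)$ with the boundary values of $G$. Then $H-G\ge0$ is the Green potential of $\mu$ in this disc. Average it over $B(x,s)$, use (E2) and the superharmonicity of $-\log|\cdot|$, and let $s\to0$. Since $x\in\Z(G)$, we obtain
\[
H(x)\lesssim\int_{B(x,2r)}\log\frac{8r}{|x-y|}\,d\mu(y)\le\int_0^{8r}\mu(B(x,s))\,\frac{ds}s=o(r).
\]
By Harnack's inequality, $G\le H\lesssim H(x)$ on $B(x,r)$.
\end{proof}

We say that $v:B_4\to(0,1]$ has \emph{bounded flux} if
\begin{equation}\label{eq.flux}
\int_{B_4}\varphi(v)|\nabla v|^2\lesssim\int_0^1\varphi(s)\,ds\qquad\text{for all Borel }\varphi\ge0 .
\end{equation}
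It suffices to check this when $\varphi$ is the indicator of an interval $\mathcal I\subset(0,1]$. Put $\psi_{\mathcal I}(s)=|\mathcal I\cap(s,\infty)|\le|\mathcal I|$. For $v\in C^2(\overline{B_4})$ and $C^1$ coefficients, the divergence theorem gives
\begin{equation}\label{eq.level}
\int_{B_4\cap\{v\in\mathcal I\}}A\nabla v\cdot\nabla v=\int_{B_4}\psi_{\mathcal I}(v)\,\D_Av-\int_{\partial B_4}\psi_{\mathcal I}(v)\,A\nabla v\cdot\nu ,
\end{equation}
where $\nu$ is the outer normal. The same computation with a cutoff, together with (E1), shows that a smooth $v:B_5\to(0,1]$ with $\D_Av\ge0$ has bounded flux.

\section{A Lipschitz substitute for the Green function}\label{S3}

Fix a nonempty compact set $E\subset\overline{B_1}$ and $0<t<1/100$. No constant will depend on $E$ or $t$ unless we say so. Integrals are over $B_4$ when no domain is shown. Set
\[
\delta=\dist(\cdot,E),\qquad d=(\delta^2+t^2)^{1/2},\qquad W=\kappa t^{-2}\min\{1,(3-\delta/t)_+\},
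\]
where $\kappa=\kappa(\Lambda)\ge1$ is chosen below. Let $A_r$ be the convolution of $A$ with a standard nonnegative mollifier supported in $B_r$. It satisfies \eqref{eq.ell}, \eqref{eq.dini} and
\begin{equation}\label{eq.moll}
|A_r-A|\le\eta(r),\qquad|\nabla A_r|+|\partial_rA_r|\le C(\Lambda)\,\eta(r)/r .
\end{equation}
With $\chi(s)=\min\{1,(s-1)_+\}$, we consider the problem
\begin{equation}\label{eq.u}
\D_au=\bb\cdot\nabla u+Wu\quad\text{in }B_4,\qquad u=1\quad\text{on }\partial B_4,
\end{equation}
in which the coefficients depend on the solution:
\[
\rho=(u+t)^{1/4},\qquad a(x)=A_{\rho(x)}(x),\qquad\bb=\kappa\,\frac{\chi(u/d)}d\,\frac{\nabla u}{\sqrt{1+|\nabla u|^2}} .
\]
Observe that $\bb\cdot\nabla u\ge0$, and that $\bb=0$ where $u\le d$. By \eqref{eq.moll},
\begin{equation}\label{eq.grada}
|\nabla a|\le C(\Lambda)\,\eta(\rho)\Big(\frac1\rho+\frac{|\nabla u|}{u+t}\Big).
\end{equation}

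\begin{lemma}[Existence and pointwise bounds]\label{lm.exist}
If $\kappa$ is large enough, then \eqref{eq.u} has a solution $u\in C^2(\overline{B_4})$ with $0<u\le\min\{1,2d\}$ and
\begin{equation}\label{eq.gradu}
|\nabla u|\lesssim\min\{1,u/t\}\qquad\text{in }B_3 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Existence.} In this paragraph the bounds may depend on $t$. Given $v\in C^1(\overline{B_4})$, form $a$ and $\bb$ with $v$ in place of $u$, truncating $v$ to $[0,1]$ in the definition of $\rho$. Let $Tv$ solve the resulting linear problem. By the $C^{1,\alpha}$ theory, $T$ is continuous and compact on $C^1(\overline{B_4})$.

If $v=sTv$ with $0\le s\le1$, then $0\le v\le1$. Since $|\bb|\le\kappa/t$, the De Giorgi--Nash estimate bounds a H\"older norm of $v$. This bounds a H\"older norm of $a$, and hence the $C^{1}$ norm of $v$. The Leray--Schauder theorem \cite[Theorem 11.3]{gt} gives a fixed point $u$. It is $C^2$ by the Schauder estimates, and positive by Harnack's inequality.

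\emph{The bound $u\le2d$.} Suppose that $\lambda=\max u/d>2$. The maximum is attained at an interior point $x$. Let $y\in E$ be nearest to $x$. The function $\lambda(|\cdot-y|^2+t^2)^{1/2}$ touches $u$ from above at $x$. So at $x$ we have
\[
u=\lambda d,\qquad|\nabla u|=\lambda\delta/d\le\lambda,\qquad D^2u\le(\lambda/d)I,\qquad\rho\ge u\ge d .
\]
By \eqref{eq.grada}, $\D_au(x)\le C_0\lambda/d$ with $C_0=C_0(\Lambda)$. If $\delta(x)<t$, then $Wu\ge\kappa\lambda/d$ at $x$. If $\delta(x)\ge t$, then $|\nabla u|\ge\lambda/\sqrt2>1$, and so $\bb\cdot\nabla u\ge\kappa\lambda/(2d)$. Both cases contradict \eqref{eq.u} once $\kappa>2C_0$.

\emph{The gradient.} Let $x\in B_3$. On $B(x,d(x)/5)\subset B_4$ we have $|\bb|\lesssim1/d(x)$ and $W\lesssim1/d(x)^2$. Hence, on the concentric disc of half the radius, $u\approx u(x)$ and $u/u(x)$ obeys a scale-invariant H\"older estimate. Put $r=\min\{d(x),\rho(x)\}/10$. For $y,z\in B(x,r)$, \eqref{eq.moll} gives
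\[
|a(y)-a(z)|\lesssim\frac{|y-z|}{\rho(x)}+\frac{|u(y)-u(z)|}{u(x)}\lesssim\Big(\frac{|y-z|}r\Big)^\alpha .
\]
The interior $C^{1,\alpha}$ estimate \cite[Theorem 8.32]{gt} yields $|\nabla u(x)|\lesssim u(x)/r$. Finally, $r\gtrsim u(x)$ and $r\gtrsim t$.
\end{proof}

We fix $\kappa$ and $u$ from now on, and we write $\g=|\nabla a|+|\bb|$.

\begin{lemma}[Integral bounds]\label{lm.int}
The function $u$ has bounded flux, and
\begin{equation}\label{eq.int}
\int\D_au\;+\;t^{-2}\int_{\{\delta\le4t\}}u\;+\;\int u\,\g^2\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
Since $u\le1$, the nonnegative function $\D_au$ is supported in $\{\delta\le1\}\subset\overline{B_2}$. So (E1) bounds the first term. Bounded flux follows from \eqref{eq.level}, because $\psi_{\mathcal I}(1)=0$.

Let $\{y_i\}$ be a maximal $t$-separated subset of $E$. The discs $B(y_i,6t)$ cover $\{\delta\le4t\}$, and $u\approx u(y_i)$ on each of them by \eqref{eq.gradu}. The discs $B(y_i,t/2)$ are disjoint, and $W=\kappa t^{-2}$ there. So the second term is at most $C\int Wu\lesssim1$.

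For the third term, $u\le2d$ gives $u|\bb|^2\le2\kappa\,\bb\cdot\nabla u\le2\kappa\,\D_au$. By \eqref{eq.grada} and \eqref{eq.flux},
\[
\int u|\nabla a|^2\lesssim\int\frac u{\rho^2}+\int_0^1\eta\big((s+t)^{1/4}\big)^2\frac{ds}{s+t}\lesssim1 .\qedhere
\]
\end{proof}

We come to the two drifts of \eqref{eq.fp}. We have no bound for $\int|\nabla u||\nabla a|$, so the next lemma depends on cancellation.

\begin{lemma}[Scalar and antisymmetric drifts]\label{lm.drifts}
Let $m=a_{ij}$ be an entry of $a$, and let $\Phi$ be Lipschitz with compact support in $B_3$. Then
\[
\Big|\int\Phi\,a\nabla u\cdot\nabla m\Big|+\Big|\int\Phi\,J\nabla u\cdot\nabla m\Big|\lesssim\|\Phi\|_\infty+\Big(\int u|\nabla\Phi|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The second integral equals $-\int u\,J\nabla\Phi\cdot\nabla m$, so \eqref{eq.int} and the Cauchy--Schwarz inequality bound it. For the first, we approximate $m$ by a solution of an adjoint equation.

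Let $Q=\D_au/u\ge0$. For $g$ Lipschitz on $\overline{B_4}$, let $\E g\in W^{1,2}_0(B_4)$ be the Lax--Milgram solution of
\begin{equation}\label{eq.H}
\int a^T\nabla(g-\E g)\cdot\nabla\varphi=\int Q\,(\E g)\,\varphi\qquad\text{for all }\varphi\in W^{1,2}_0(B_4).
\end{equation}
The map $\E$ is linear. Testing with $(\pm(g-\E g)-\|g\|_\infty)_+$ shows that $|g-\E g|\le\|g\|_\infty$. Testing with $\E g$ gives $\int|\nabla\E g|^2+\int Q(\E g)^2\lesssim\int|\nabla g|^2$. Testing the equation $\D_au=Qu$ with $(\E g)^2/u$ gives
\[
\int(\E g)^2\frac{a\nabla u\cdot\nabla u}{u^2}=2\int\E g\,\frac{a\nabla u}u\cdot\nabla\E g+\int Q(\E g)^2 .
\]
Together these imply
\begin{equation}\label{eq.hardy}
\|\E g\|_\infty\le2\|g\|_\infty,\qquad\int(\E g)^2\frac{|\nabla u|^2}{u^2}\lesssim\int|\nabla g|^2 .
\end{equation}

Let $g_s$ be the $(i,j)$ entry of $A_{s^{1/4}}$, so that $\int|\nabla g_s|^2\lesssim s^{-1/2}$. Put $H=g_t-\E g_t$. Then $|H|\le\Lambda$, and we claim that
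\begin{equation}\label{eq.claim}
\int_{B_3}u|\nabla H|^2\lesssim1,\qquad\int(m-H)^2\frac{|\nabla u|^2}u\lesssim1 .
\end{equation}
For the first bound, take $\varphi=\zeta^2uH$ in \eqref{eq.H}, where $\zeta\in C_c^\infty(B_4)$ equals $1$ on $B_3$. The right side is bounded, since $\int Qu\lesssim1$. The term in which the derivative falls on $u$ is
\[
\frac12\int\zeta^2a\nabla u\cdot\nabla H^2=-\frac12\int H^2\big(\zeta^2\D_au+a\nabla u\cdot\nabla\zeta^2\big),
\]
which is bounded by Lemma \ref{lm.int}. The term with $\nabla\zeta$ is handled by Young's inequality.

For the second bound, let $s=2^kt\le2$ with $k\ge1$, and write
\[
m-H=(m-g_t)+\E(g_t-g_s)+\E g_s .
\]
On $\{s/2<u\le s\}$, the first two terms are $O(\eta(2s^{1/4}))$ by \eqref{eq.moll} and \eqref{eq.hardy}. So \eqref{eq.flux} and \eqref{eq.hardy} give
\[
\int_{\{s/2<u\le s\}}(m-H)^2\frac{|\nabla u|^2}u\lesssim\eta(2s^{1/4})^2+s\int(\E g_s)^2\frac{|\nabla u|^2}{u^2}\lesssim\eta(2s^{1/4})^2+s^{1/2}.
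\]
The sum over $k$ is bounded by \eqref{eq.dini}. On $\{u\le t\}$ we have $m-H=(m-g_t)+\E g_t$ and $|m-g_t|\lesssim u/t$. This set contributes at most $Ct^{-2}\int_0^ts\,ds+Ct^{1/2}$. The claim is proved.

Finally, \eqref{eq.H} with $\varphi=u\Phi$ and an integration by parts give
\begin{align*}
\int\Phi\,a\nabla u\cdot\nabla H&=\int\Phi\,(\E g_t)\,\D_au-\int u\,a^T\nabla H\cdot\nabla\Phi,\\
\int\Phi\,a\nabla u\cdot\nabla(m-H)&=-\int\Phi\,(m-H)\,\D_au-\int(m-H)\,a\nabla u\cdot\nabla\Phi .
\end{align*}
Add these identities, and apply \eqref{eq.int}, \eqref{eq.claim} and the Cauchy--Schwarz inequality.
\end{proof}

Let $S$ be the symmetric part of $a$, and write $a^T=S+\gamma J$, $P=S^{1/2}$ and $\beta=\det P$. By \eqref{eq.gradu}, we can fix a constant $C_1\ge10$ such that $X=P\nabla u$ satisfies $|X|\le C_1$ on $B_3$. On the open set $\{\nabla u\ne0\}$, define
\[
w=\log(|X|/C_1),\qquad \mathbf e=X/|X|=(\cos\theta,\sin\theta).
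\]
The angle $\theta$ is defined only locally, but $\nabla\theta$ is well defined. The fields $J\nabla\theta$ and $J\nabla w$ are divergence free on this set, in the sense of distributions.

\begin{lemma}[A Cauchy--Riemann system]\label{lm.cr}
On $\{\nabla u\ne0\}$ we have
\begin{equation}\label{eq.cr}
a^T\nabla w=\beta J\nabla\theta+\gamma J\nabla w+R,\qquad R=\frac{\D_au}{|X|}P\mathbf e+\sum_{i,j}N_{ij}\nabla a_{ij},
\end{equation}
and
\begin{equation}\label{eq.split}
R\cdot\nabla u=\D_au+\sum_{i,j}\big(p_{ij}\,a\nabla u+q_{ij}\,J\nabla u\big)\cdot\nabla a_{ij}.
\end{equation}
Here the matrices $N_{ij}$ and the scalars $p_{ij},q_{ij}$ are universal smooth functions of $(a,\mathbf e)$.
\end{lemma}

\begin{proof}
The Jacobian matrix of $X$ is $DX=PD^2u+Y$, where $Y_{ik}=\sum_j\partial_kP_{ij}\,\partial_ju$. Also $(DX)^T\mathbf e=|X|\nabla w$ and $(DX)^TJ\mathbf e=|X|\nabla\theta$. With $M=P(D^2u)P$, this gives
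\[
|X|P\nabla w=M\mathbf e+PY^T\mathbf e,\qquad|X|P\nabla\theta=MJ\mathbf e+PY^TJ\mathbf e .
\]
Symmetric $2\times2$ matrices satisfy $M=JMJ+(\tr M)I$ and $PJP=\beta J$. Therefore
\[
S\nabla w=\beta J\nabla\theta+|X|^{-1}P\big[(\tr M)\mathbf e+PY^T\mathbf e-JPY^TJ\mathbf e\big].
\]
Now $\tr M=\D_au-\sum_{i,j}\partial_ia_{ij}\,\partial_ju$ and $\nabla u=|X|P^{-1}\mathbf e$. Since $P$ is a smooth function of $a$, we obtain \eqref{eq.cr}.

Next, $P\mathbf e\cdot\nabla u=|X|$. The determinant of the pair $(a\nabla u,J\nabla u)$ is $a\nabla u\cdot\nabla u=|X|^2$. Expanding $N_{ij}^T\nabla u$ in this basis by Cramer's rule gives \eqref{eq.split}.
\end{proof}

\section{Proof of Theorems \ref{Main1} and \ref{Main2}}\label{S4}

We keep the notation of Section \ref{S3}. Both theorems will follow from an estimate at the single scale $t$.

\begin{proposition}[Quantitative version]\label{pr.main}
Assume in addition that $A$ is smooth, and let $0<\eps<1$. Let $G\in C^\infty(B_5)$ satisfy
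\[
\D_AG\ge0,\qquad0<G\le\min\{1,d\},\qquad G\le\eps t\ \text{ on }\{\delta\le3t\}.
\]
Then for every $N\ge2$,
\begin{equation}\label{eq.quant}
\int_{\{\delta<t\}}\D_AG\lesssim\frac1{\log N}+\sqrt\eps+Nt+\frac N{\log\big(1+\frac12\log\frac1\eps\big)} .
\end{equation}
\end{proposition}

Steps I--III prove the proposition, and Step IV deduces the theorems.

\subsection{Step I: $u$ is rarely much smaller than $t$ where it is absorbed}
We claim that
\begin{equation}\label{eq.loglog}
\int Wu\,\log\Big(1+\log\frac{C_1t}u\Big)\lesssim1 .
\end{equation}
For $n\ge2$, define $F=F_n$ on $(-\infty,0]$ by $F(0)=0$ and $F'(s)=\big(\frac1{1-s}-\frac1n\big)_+$. Then
\begin{equation}\label{eq.F}
s\le F(s)\le0,\qquad0\le F'\le\sqrt{F''}\le1\quad\text{a.e.},
\end{equation}
and $|F_n(s)|$ increases to $\log(1-s)$ as $n\to\infty$. Since $F$ is constant near $-\infty$, the functions $F(w)$ and $F'(w)$ extend to Lipschitz functions on $B_3$, and $F'(w)$ vanishes near the critical points of $u$.

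Let $\zeta_0\in C_c^\infty(B_3)$ equal $1$ on $B_2$, with $0\le\zeta_0\le1$. Put $\zeta_1=\min\{1,(\delta/t-3)_+\}$ and $\zeta=\zeta_0\zeta_1$. By \eqref{eq.int},
\begin{equation}\label{eq.zeta}
\int u\,(\g^2+|\nabla\zeta|^2)\lesssim1 .
\end{equation}
On the support of $\zeta$ we have $W=0$. So \eqref{eq.u} and \eqref{eq.cr} give $|R|\lesssim\g$ and $|\nabla\theta|\lesssim|\nabla w|+\g$ there. Set
\[
\mathcal S=\int\zeta^2uF''(w)|\nabla w|^2<\infty,\qquad\mathcal T=\int\zeta^2\,a\nabla u\cdot\nabla F(w).
\]

\subsubsection{An upper bound for $\mathcal T$}
Multiply \eqref{eq.cr} by $\nabla\varphi$, where $\varphi=\zeta^2uF'(w)$, and integrate. As in \eqref{eq.fp}, the terms with $J$ turn into drifts:
\[
\int(\beta J\nabla\theta+\gamma J\nabla w)\cdot\nabla\varphi=-\int\varphi\,(J\nabla\theta\cdot\nabla\beta+J\nabla w\cdot\nabla\gamma).
\]
Expanding $\nabla\varphi$ in the other two terms, we find that
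\[
\mathcal T+\Lambda^{-1}\mathcal S\le\int\zeta^2F'(w)\,R\cdot\nabla u+C\int\zeta u\,\big(F'(w)+F''(w)\big)(|\nabla w|+\g)(\g+|\nabla\zeta|).
\]
By \eqref{eq.F} and \eqref{eq.zeta}, the last integral is at most $C(1+\mathcal S^{1/2})$.

In the first integral on the right, insert \eqref{eq.split}. The term $\D_au$ contributes at most $C$. To the other terms we apply Lemma \ref{lm.drifts}, with $\Phi=\zeta^2F'(w)p_{ij}$ or $\Phi=\zeta^2F'(w)q_{ij}$. These functions are Lipschitz and satisfy
\[
|\Phi|\lesssim1,\qquad|\nabla\Phi|\lesssim\zeta\sqrt{F''(w)}\,|\nabla w|+\g+|\nabla\zeta| ,
\]
so $\int u|\nabla\Phi|^2\lesssim1+\mathcal S$. We conclude that $\mathcal T+\Lambda^{-1}\mathcal S\le C(1+\mathcal S^{1/2})$. Hence $\mathcal T\le C$, uniformly in $n$.

\subsubsection{A lower bound for $\mathcal T$}
Let $\xi=1-\zeta_1^2$. It is supported in $\{\delta\le4t\}$, it equals $1$ on the support of $W$, and $\zeta^2=\zeta_0^2-\xi$. Integrating by parts and using $F\le0\le\D_au$, we get
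\[
\mathcal T\ge-\int F(w)\,a\nabla u\cdot\nabla\zeta_0^2+\int F(w)\,a\nabla u\cdot\nabla\xi .
\]
The first integral is bounded, since $|F(w)||\nabla u|\lesssim|w|e^w\le1$.

On $\{\delta\le4t\}$, put $w_0=\log(u/(C_1t))$. There $w_0\le0$ because $u\le2d$, and $w-w_0\le C$ by \eqref{eq.gradu}. Thus
\[
|F(w)-F(w_0)||\nabla u|\lesssim|w-w_0|\,e^{w-w_0}\,\frac ut\lesssim\frac ut .
\]
As $|\nabla\xi|\le2/t$, \eqref{eq.int} allows us to replace $F(w)$ by $F(w_0)$ in the second integral at a bounded cost. Another integration by parts gives
\[
\int F(w_0)\,a\nabla u\cdot\nabla\xi=\int\xi\,|F(w_0)|\,\D_au-\int\xi F'(w_0)\frac{a\nabla u\cdot\nabla u}u\ge\int|F(w_0)|\,Wu-C,
\]
by \eqref{eq.gradu} and \eqref{eq.int}. So $\int|F_n(w_0)|Wu\lesssim1$. Letting $n\to\infty$ proves \eqref{eq.loglog}.

\subsection{Step II: Moving the mass of $\D_AG$ to the potential $W$}
Let $V=\D_AG/G\ge0$, and let $\tG\in C^2(\overline{B_4})$ solve
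\[
\D_A\tG=(V+W)\tG\quad\text{in }B_4,\qquad\tG=G\quad\text{on }\partial B_4 .
\]
The maximum principle gives $0<\tG\le G$. Hence
\begin{equation}\label{eq.normal}
A\nabla\tG\cdot\nu\ge A\nabla G\cdot\nu\qquad\text{on }\partial B_4 .
\end{equation}
Integrating \eqref{eq.normal} over the circle yields $\int V(G-\tG)\le\int W\tG$.

Cover $\{\delta<t\}$ by discs of radius $t/2$, centered in this set, whose doubles have bounded overlap. On the doubles $W=\kappa t^{-2}$, so (E1) gives $\int_{\{\delta<t\}}V\tG\le\int_{\{\delta<t\}}\D_A\tG\lesssim\int W\tG$. Adding the two estimates, we obtain
\begin{equation}\label{eq.sweep}
\int_{\{\delta<t\}}\D_AG\lesssim\int W\tG .
\end{equation}

By (E1) again, $\int W\tG\le\int_{B_2}\D_A\tG\lesssim1$ and $\int V\tG\le\int\D_AG\lesssim1$. Subtract \eqref{eq.level} for $G$ from \eqref{eq.level} for $\tG$, and use \eqref{eq.normal}. This gives
\[
\int_{\{\tG\in\mathcal I\}}A\nabla\tG\cdot\nabla\tG\le|\mathcal I|\int\D_A\tG+\int_{B_4\cap\{G\in\mathcal I\}}A\nabla G\cdot\nabla G\lesssim|\mathcal I| .
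\]
So $\tG$ has bounded flux.

\subsection{Step III: Comparison of $\tG$ with $u$}
Let $h=\log\big(\tG/(u+t^3)\big)$ and $\mathcal O=\{h>0\}$. The closure of $\mathcal O$ lies in $B_4$, because $\tG\le1=u$ on the circle. On $\mathcal O$ we have $u<\tG\le d$. Hence $\bb=0$ and $\D_au=Wu$ there.

Test the equation of $\tG$ with $h_+$ and that of $u$ with $(e^h-1)_+$, and subtract. Since $e^h\nabla u=\nabla\tG-\tG\nabla h$, we get
\begin{align*}
\int h_+\D_A\tG-\int(e^h-1)_+Wu&=\int_{\mathcal O}(a-A)\nabla\tG\cdot\nabla h-\int_{\mathcal O}\tG\,a\nabla h\cdot\nabla h\\
&\le C\int_{\mathcal O}|a-A|^2\frac{|\nabla\tG|^2}{\tG}.
\end{align*}
On $\mathcal O$ we have $u+t\le2\tG^{1/3}$, so $|a-A|\le\eta(2\tG^{1/12})$. By \eqref{eq.flux} and \eqref{eq.dini}, the last integral is at most $C\int_0^1\eta(2s^{1/12})^2ds/s\lesssim1$. Moreover $(e^h-1)_+Wu\le W\tG\le\D_A\tG$. Therefore
\begin{equation}\label{eq.entropy}
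\int h_+W\tG\lesssim1 .
\end{equation}

We split $\int W\tG$ into three parts.
\begin{itemize}
\item The set $\{h>\log N\}$ contributes at most $C/\log N$, by \eqref{eq.entropy}.
\item Where $W>0$ and $u>\sqrt\eps\,t$, we have $\tG\le\eps t\le\sqrt\eps\,u$. This set contributes at most $\sqrt\eps\int Wu\lesssim\sqrt\eps$.
\item On the rest, $\tG\le N(u+t^3)$ and $u\le\sqrt\eps\,t$. By \eqref{eq.loglog} and the bound $t^3\int W\lesssim t$, this set contributes at most $CN/\log(1+\frac12\log\frac1\eps)+CNt$.
\end{itemize}
In view of \eqref{eq.sweep}, Proposition \ref{pr.main} is proved.\qed

\subsection{Step IV: Removing the smoothness assumptions}
Let $G$ and $\mu$ be as in Theorem \ref{Main2}, and suppose that \eqref{eq.main2} fails. By Egorov's theorem there is a compact set $E$ with $\mu(E)>0$ on which $m_G(x,r)/r\to0$ uniformly. After restricting $E$ to a small disc and dilating, which preserves \eqref{eq.dini}, we may assume that $E\subset\overline{B_1}$ and $B_8\subset U$. By (E1), $G$ is bounded on $B_7$. So
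\[
\epsilon(r)=r^{-1}\esssup_{B_7\cap\{\delta<r\}}G
\]
is bounded, and it tends to $0$ with $r$. Multiplying $G$ by a positive constant, we may assume that $\epsilon\le c_0$, where $c_0=c_0(\Lambda)$ is small.

Let $k_j$ be the mollifier at scale $1/j$, and put $A^j=A*k_j$. Let $v_j$ solve $\D_{A^j}v_j=\mu*k_j$ in $B_6$ with boundary values $G*k_j$. The energy estimate gives
\[
\|\nabla(v_j-G*k_j)\|_{L^2(B_6)}\lesssim\|(A\nabla G)*k_j-A^j\nabla(G*k_j)\|_{L^2(B_6)}\to0 .
\]
Put $G_j=\frac12\big(v_j+(v_j^2+j^{-2})^{1/2}\big)$. This is a smooth, positive, convex and increasing function of $v_j$, so $\D_{A^j}G_j\ge0$. The sequence $G_j$ is bounded in $W^{1,2}(B_6)$ and tends to $G$ in $L^2(B_6)$. Hence $\D_{A^j}G_j\to\mu$ in the sense of distributions, and for each $t>0$,
\[
\mu(E)\le\liminf_{j\to\infty}\int_{\{\delta<t\}}\D_{A^j}G_j .
\]
For fixed $t$, (E1) shows that, uniformly for $x\in B_5$,
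\[
G_j(x)\le Ct^{-2}\int_{B(x,t)}G_j\le C(\delta(x)+t)\,\epsilon(\delta(x)+t)+o(1)\qquad\text{as }j\to\infty .
\]
Given $\eps$, the hypotheses of Proposition \ref{pr.main} therefore hold for $A^j$ and $G_j$, provided that $t$ is small and then $j$ is large. So $\mu(E)$ is at most a constant times the right side of \eqref{eq.quant}. Letting $t\to0$, then $\eps\to0$, and then $N\to\infty$ gives $\mu(E)=0$, a contradiction.

This proves \eqref{eq.main2}. The second assertion of Theorem \ref{Main2} follows from Lemma \ref{lm.growth}. Theorem \ref{Main1} follows by applying Theorem \ref{Main2} to $A^T$ and the Green function, and using (E3) and (E4).\qed

\section{Proof of Theorem \ref{Main3}}\label{S5}

We identify $\R^2$ with $\mathbb C$ and write $z=x+iy$. Concavity gives $\eta(\lambda r)\le\lambda\eta(r)$ for $\lambda\ge1$, which we use without comment. In this section $C$ is absolute, and $C_q$ may depend on the parameter $q$ below.

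\subsection{Step 1: Construction of a homeomorphism}
Let $q\ge10$ be a large absolute integer, fixed in Step 3. Let $c>0$ be small in terms of $q$ and $\eta(1)$. Put
\[
n_j=q^j,\qquad\alpha_j=c\,\eta(q^{-2j}).
\]
The sequence $\alpha_j$ is small and nonincreasing, and $\sum\alpha_j^2=\infty$ by hypothesis. Fix $\psi\in C_c^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. For $j\ge1$ define
\[
\phi_j(z)=z+i\,\frac{\alpha_j}{n_j}\,\psi(n_jy)\sin(n_jz),\qquad\Sigma_j=\{|y|<2/n_j\}.
\]
Then $|\phi_j(z)-z|\le4\alpha_j/n_j$ and $|D\phi_j-I|+n_j^{-1}|D^2\phi_j|\le C\alpha_j$. So $\phi_j$ is a $2$-bi-Lipschitz diffeomorphism of the plane. It is the identity outside $\Sigma_j$, and it is holomorphic on $\{|y|<1/n_j\}\supset\Sigma_{j+1}$. By induction, $\Phi_j=\phi_1\circ\dots\circ\phi_j$ is univalent on $\{|y|<1/n_j\}$. We let $\Phi_0$ be the identity.

Since $q>2$, the limits $\Theta_j=\lim_k\phi_{j+1}\circ\dots\circ\phi_k$ exist uniformly. The map $\Theta_j$ is the identity outside $\Sigma_{j+1}$, and
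\begin{equation}\label{eq.tail}
|\Theta_j(z)-z|\le8\alpha_{j+1}/n_{j+1}.
\end{equation}
The finite compositions obey the same bound. Put $\Phi=\Theta_0=\Phi_j\circ\Theta_j$. We claim that
\begin{equation}\label{eq.lower}
|\Phi(z)-\Phi(z')|\ge\tfrac18\,s\min\{s+|y|,4\},\qquad s=|z-z'|>0 .
\end{equation}
Let $j\ge0$ be the least integer with $s+|y|>4/n_{j+1}$. If $s<1/n_{j+1}$, then $\Theta_j$ fixes both points. Otherwise \eqref{eq.tail} gives $|\Theta_j(z)-\Theta_j(z')|\ge s/2$. In both cases $|\Phi(z)-\Phi(z')|\ge2^{-j-1}s\ge s/(2n_j)$, and \eqref{eq.lower} follows.

Thus $\Phi$ is continuous, injective and proper, so it is a homeomorphism of the plane. It commutes with translation by $2\pi$, it is the identity outside $\Sigma_1$, and it is a diffeomorphism off the real axis.

\subsection{Step 2: The domain and the coefficients}
Put $\M=D\Phi\,D\Phi^T/\det D\Phi$ off the real axis, and $\M=I$ on it. On $\Sigma_j\setminus\Sigma_{j+1}$ we have $\Phi=\Phi_{j-1}\circ\phi_j$. There $\M$ is the corresponding matrix of $\phi_j$, conjugated by the rotation through $\arg\Phi_{j-1}'\circ\phi_j$. By Koebe's distortion theorem, $|\Phi_{j-1}''/\Phi_{j-1}'|\le Cn_j$ on $\Sigma_j$. So $|\M-I|+n_j^{-1}|\nabla\M|\le C\alpha_j$ on $\Sigma_j\setminus\Sigma_{j+1}$. Also $\M=I$ outside $\Sigma_1$. Hence
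\[
|\M-I|+|y||\nabla\M|\le C_qc\,\eta(\min\{y^2,1\}).
\]

Let $s=|z-z'|$. If $|y|\le2s$, this gives $|\M(z)-\M(z')|\le C_qc\,\eta(\min\{s^2,1\})$. If $2s<|y|\le1$, it gives the bound $C_qc\,\eta(y^2)s/|y|\le C_qc\,\eta(s|y|)$. In the remaining case the difference is zero. By \eqref{eq.lower}, the matrix $\M\circ\Phi^{-1}$ has modulus of continuity at most $C_qc\,\eta$.

Let $\pi(z)=e^{iz}$. There is a homeomorphism $\Psi$ of the plane with $\Psi\circ\pi=\pi\circ\Phi$, and it is the identity near $0$ and $\infty$. Define
\[
\Omega=\Psi(B_1),\qquad A=\frac{D\Psi\,D\Psi^T}{\det D\Psi}\circ\Psi^{-1}\ \text{ off }\partial\Omega,\qquad A=I\ \text{ on }\partial\Omega .
\]
Then $A$ is symmetric with determinant one. The matrix $A\circ\pi$ is $\M\circ\Phi^{-1}$ conjugated by the rotation through $\arg\pi'$, and $A=I$ outside a fixed annulus. Since $\eta(1)r\le\eta(r)$ for $r\le1$, the modulus of continuity of $A$ is at most $C_qc\,\eta$. For small $c$, all the conditions on $A$ in the theorem hold.

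By a change of variables, $\D_Av=0$ in $\Omega$ if and only if $v\circ\Psi$ is harmonic in $B_1$. So $\omega=\omega^0_L$ is the image under $\Psi$ of normalized arc length on the unit circle. Other poles give the same null sets, by Harnack's inequality.

\subsection{Step 3: The elliptic measure has zero density}
For real $x$ we have $\Phi_k'(x)=\prod_{j\le k}\big(1+i\alpha_j\cos(n_jz_j)\big)$, where $z_j=\phi_{j+1}\circ\dots\circ\phi_k(x)$. By \eqref{eq.tail}, $|\cos(n_jz_j)-\cos(n_jx)|\le C\alpha_j/q$. Since $\log|1+is|\ge s^2/4$ for $s\in[-1,1]$, we obtain
\[
\log|\Phi_k'(x)|\ge\sum_{j\le k}\alpha_j^2\Big(\frac18+\frac18\cos(2n_jx)-\frac Cq\Big).
\]
Fix $q$ with $C/q\le1/16$, and put $\sigma_k=\sum_{j\le k}\alpha_j^2\to\infty$. The lacunary series $\sum_j\alpha_j^2\sigma_j^{-1}\cos(2n_jx)$ has square summable coefficients, so it converges almost everywhere \cite[Chapter V]{zyg}. By Kronecker's lemma, $\sum_{j\le k}\alpha_j^2\cos(2n_jx)=o(\sigma_k)$ almost everywhere. Hence $|\Phi_k'(x)|\to\infty$ for almost every $x$.

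Fix such an $x$, and let $x'$ be real with $1/(4n_{k+1})<|x-x'|\le1/(4n_k)$. By \eqref{eq.tail}, the points $\Theta_k(x)$ and $\Theta_k(x')$ lie in $B(x,1/(2n_k))$ and are at least $|x-x'|/2$ apart. As $\Phi_k$ is univalent on $B(x,1/n_k)$, Koebe's theorem gives
\[
|\Phi(x)-\Phi(x')|\ge C^{-1}|\Phi_k'(x)|\,|x-x'| .
\]
So $|\Phi(x)-\Phi(x')|/|x-x'|\to\infty$ as $x'\to x$. Since $\Psi$ is a homeomorphism, it follows that $\omega(B(\zeta,r))=o(r)$ at $\zeta=\Psi(e^{ix})$. This holds for $\omega$-a.e. $\zeta$. By (E4), $\omega$ vanishes on every set of $\sigma$-finite length.\qed

\begin{thebibliography}{HKM}
\bibitem[AIM]{aim} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton Univ. Press, 2009.
\bibitem[CFK]{cfk} L. Caffarelli, E. Fabes and C. Kenig, Completely singular elliptic-harmonic measures, \emph{Indiana Univ. Math. J.} 30 (1981).
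\bibitem[Ca]{car} L. Carleson, On the support of harmonic measure for sets of Cantor type, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 10 (1985).
\bibitem[DM]{dm} G. David and S. Mayboroda, Good elliptic operators on Cantor sets, \emph{Adv. Math.} 383 (2021).
\bibitem[DK]{dk} H. Dong and S. Kim, Green's matrices of second order elliptic systems with measurable coefficients in two dimensional domains, \emph{Trans. Amer. Math. Soc.} 361 (2009).
\bibitem[FJK]{fjk} E. Fabes, D. Jerison and C. Kenig, Necessary and sufficient conditions for absolute continuity of elliptic-harmonic measure, \emph{Ann. of Math.} 119 (1984).
\bibitem[FKP]{fkp} R. Fefferman, C. Kenig and J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations, \emph{Ann. of Math.} 134 (1991).
\bibitem[FP]{fp} J. Feneuil and B. Poggi, Generalized Carleson perturbations of elliptic operators and applications, \emph{Trans. Amer. Math. Soc.} 375 (2022).
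\bibitem[GT]{gt} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem[G1]{gm} I. Guill\'en-Mola, The Hausdorff dimension of planar elliptic measures via quasiconformal mappings, preprint, 2025.
\bibitem[G2]{gm2} I. Guill\'en-Mola, On the packing-dimension analogue of Bourgain's constant, arXiv:2611.16945.
\bibitem[GPT]{gpt} I. Guill\'en-Mola, M. Prats and X. Tolsa, The dimension of planar elliptic measures arising from Lipschitz matrices in Reifenberg flat domains, preprint, 2024.
\bibitem[HKM]{hkm} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford Univ. Press, 1993.
\bibitem[JW]{jw} P. Jones and T. Wolff, Hausdorff dimension of harmonic measures in the plane, \emph{Acta Math.} 161 (1988).
\bibitem[LSW]{lsw} W. Littman, G. Stampacchia and H. Weinberger, Regular points for elliptic equations with discontinuous coefficients, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
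\bibitem[Mak]{mak} N. Makarov, On the distortion of boundary sets under conformal mappings, \emph{Proc. London Math. Soc.} 51 (1985).
\bibitem[Mat]{mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.
\bibitem[Pe]{per} P. Perstneva, Good elliptic operators on snowflakes, preprint, 2023.
\bibitem[Po]{pom} Ch. Pommerenke, On conformal mapping and linear measure, \emph{J. Analyse Math.} 46 (1986).
\bibitem[Sw]{swe} C. Sweezy, The Hausdorff dimension of elliptic measure: a counterexample to the Oksendahl conjecture in $\R^2$, \emph{Proc. Amer. Math. Soc.} 116 (1992).
\bibitem[TKB]{tkb} J. Taylor, S. Kim and R. Brown, The Green function for elliptic systems in two dimensions, \emph{Comm. Partial Differential Equations} 38 (2013).
\bibitem[W1]{wol} T. Wolff, Plane harmonic measures live on sets of $\sigma$-finite length, \emph{Ark. Mat.} 31 (1993).
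\bibitem[W2]{wol2} T. Wolff, Counterexamples with harmonic gradients in $\R^3$, in \emph{Essays on Fourier Analysis in Honor of Elias M. Stein}, Princeton Univ. Press, 1995.
\bibitem[Zy]{zyg} A. Zygmund, \emph{Trigonometric Series}, 2nd ed., Cambridge Univ. Press, 1959.
\end{thebibliography}

\end{document}
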